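# The (non)existence of special Lagrangians in abelian threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Denef proposed that the special Lagrangian submanifolds of a Calabi-Yau threefold are governed by split attractor flows. We prove an exact form of this correspondence for all polarized abelian threefolds. A rational homology class has a multiple represented by a smooth, connected, embedded special Lagrangian if and only if it is the charge of an attractor flow tree. Both conditions are equivalent to two explicit inequalities on the periods. The result holds at every point of moduli space, however far from a wall of marginal stability, and in particular at all regular attractor points. We show that passing to a multiple is unavoidable, and give an application to a simply connected Calabi-Yau threefold.

## 1 Introduction

Which homology classes of a Calabi-Yau manifold contain a special Lagrangian submanifold (SLG)? For a string theorist this asks for the classical spectrum of wrapped BPS branes. For a geometer it is the basic existence problem for one of the calibrations of Harvey and Lawson [HL]. In complex dimension two, hyperkähler rotation turns it into a question about holomorphic curves. In dimension three there is no such shortcut.

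An answer was proposed by Denef [D1], building on supergravity results [D2, DGR]. If the complex structure is moved along an attractor flow, an SLG should deform and now and then split, tracing out a flow tree. Running the tree backwards should assemble an SLG from simple pieces. As pointed out in [D1], three things can go wrong. SLGs are not known to exist at the attractor points where the tree ends. The pieces need not be connectable, especially if they occur with multiplicity. Finally, the deformation may run into singularities.

We prove the correspondence for abelian threefolds, with no assumption on any of these points. To state it we need some periods of a class $\Gamma$, defined in section 2. They are the central charge $Z$, the symmetric $3\times3$ matrix $S$ of periods of type $(1,2)$, and the combination

$$\delta=|Z|^3-|Z|\operatorname{tr}S\bar S+\frac{2}{|Z|}\operatorname{Re}(Z\det S).\tag{1.1}$$

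We also need Hitchin's quartic invariant $I(\Gamma)$, which does not depend on the moduli. We write $\|S\|$ for the operator norm. The word *primitive* is meant in the sense of Lefschetz.

**Theorem.** *Let $X$ be a flat Calabi-Yau six-torus with rational Kähler class, and let $0\neq\Gamma\in H_3(X,\mathbb Q)$. The following are equivalent.*

*(i) A positive multiple of $\Gamma$ is the class of a compact, connected, smoothly embedded SLG in $X$.*

*(ii) $\Gamma$ is primitive, $\|S\|\le|Z|$ and $\delta\ge0$, where the last inequality is strict if $I(\Gamma)<0$.*

*(iii) $\Gamma$ is primitive, and is the charge of an attractor flow tree with rational branch charges starting at $X$.*

*The tree in (iii) can be taken to have at most three terminal branches.*

In particular, a class with a regular attractor point has a multiple represented by a smooth SLG there, and also at *every* other point of moduli space. For abelian threefolds, and up to multiples, this solves the existence problem posed in the conclusions of [D1]. The multiple cannot be dropped: we give a class for which the smallest admissible multiple diverges as a wall is approached.

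The main difficulty is that gluing theorems only produce SLGs near very special complex structures. Our way around this is arithmetic. We write $\Gamma$ as a sum of three real Lagrangian planes of equal phase, and show that they can be chosen so that a real symplectic map *fixing $\Gamma$* makes all three rational. The resulting tori can be glued, but in the wrong complex structure. We then approximate the symplectic map by a rational one, still fixing $\Gamma$. This gives an isogeny which carries the glued SLG back to the complex structure we started from. No SLG ever has to be followed over a long distance in moduli space.

The paper is organized in the following way. Section 2 collects the linear algebra we need and computes the cone spanned by special Lagrangian planes. In section 3 we follow this cone along attractor flows, and show that (i) and (iii) each imply (ii). Section 4 contains the construction just sketched, and proves the two converse implications. Section 5 gives examples. Two technical arguments are placed in appendices.

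Several ingredients come from earlier work. The analysis is that of McLean [Mc] and Joyce [J]. Smooth SLGs were obtained from two flat tori by D. A. Lee [Le], in nearby complex structures, and from a cycle of three flat tori by Liu and Yau [LY], also with attractor flows in mind. Hattori [Ht] glued cycles of SLGs in hyperkähler manifolds. More recent existence results on threefolds concern collapsing limits [CL, CLL] or products near a large complex structure limit [St]. As far as we know, no necessary and sufficient criterion, valid for all classes throughout a moduli space of compact threefolds, has been proved before. That calibrated cycles in flat tori are constrained by a convex cone goes back to Lawson [La]. The reduction to diagonal planes in section 2.3 is in the spirit of [DH, Mo], and the dual problem of forms that vanish on no Lagrangian plane is studied in [Hd]. For attractors on $T^6$ and the role of the quartic, see [M, BD].

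There are also related results on the mirror side. Stability conditions on abelian threefolds were constructed in [MP, BMS], and [BMS] uses isogenies and rational approximation to prove a necessary inequality for stable objects. That BPS indices can jump only when the quartic is negative was found in [Se, OPT]. Our theorem is consistent with this, but makes no use of mirror symmetry.

## 2 Some (multi)linear algebra of the six-torus

Let $X=V/\Lambda$ with $V=\mathbb R^6$, and fix a constant symplectic form $\omega$ with rational periods. The moduli space $\mathcal M$ is the Siegel space of linear complex structures $J$ compatible with $\omega$. Given $J$, we use unitary coordinates $z_j=x_j+iy_j$, with $\omega=\sum dx_j\wedge dy_j$ and $\Omega=dz_1\wedge dz_2\wedge dz_3$. An SLG of phase $\alpha$ is an oriented 3-manifold on which $\omega$ vanishes and $e^{-i\alpha}\Omega$ is the volume form.

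### 2.1 Charges and planes

We have $H_3(X,\mathbb R)=\bigwedge^3V$, and the class of an oriented 3-manifold is the integral of its unit tangent 3-vector. Lagrangian classes therefore lie in the 14-dimensional space $W$ of primitive 3-vectors, those whose contraction with $\omega$ vanishes.

By a *plane* we mean a nonzero decomposable element of $W$, that is, an oriented Lagrangian subspace with a positive weight. Planes span $W$. A rational plane is a positive rational multiple of the class of a flat Lagrangian subtorus. Rational Darboux bases are dense among all Darboux bases, so rational planes are dense among planes.

For a Darboux basis $e_j,f_j$, write $e_{123}=e_1\wedge e_2\wedge e_3$, and define a pairing by

$$\Gamma\wedge\Gamma'=\langle\Gamma,\Gamma'\rangle\,e_{123}\wedge f_{123}.$$

This is a fixed nonzero rational multiple of the intersection product. Two planes are transverse exactly when their pairing is nonzero.

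The periods of $\Gamma$ are

$$Z=\Omega(\Gamma),\qquad S_{jk}=\tfrac12\epsilon_{klm}\,(dz_j\wedge d\bar z_l\wedge d\bar z_m)(\Gamma).$$

By the Hodge decomposition, $\Gamma\mapsto(Z,S)$ identifies $W$ with $\mathbb C\oplus\operatorname{Sym}^2\mathbb C^3$. A matrix $U\in U(3)$ acts by

$$Z\mapsto(\det U)Z,\qquad S\mapsto\overline{\det U}\;USU^T,\tag{2.1}$$

and the unit plane $\mathbb R^3$ has $(Z,S)=(1,\mathbf 1)$. By Takagi's factorization, any $S$ can be made diagonal by an element of $SU(3)$. We write $s_j=S_{jj}$. Diagonal $S$ means that $\Gamma$ lies in the tensor product $\mathbb R^2\otimes\mathbb R^2\otimes\mathbb R^2$ of the three complex coordinate axes.

In terms of periods,

$$\langle\Gamma,\Gamma'\rangle=-\tfrac14\operatorname{Im}\big(\bar ZZ'+\operatorname{tr}\bar SS'\big).\tag{2.2}$$

It is enough to check this on pairs of planes. By $U(3)$ invariance we may take these to be $\mathbb R^3$ and $\operatorname{diag}(e^{i\phi_j})\mathbb R^3$, and then both sides equal $\prod\sin\phi_j$.

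Whenever a phase $\alpha$ has been singled out, we rotate the coordinates to make it zero. We put $W_0=\{\operatorname{Im}Z=0\}$, and call a plane *aligned* if it has $Z>0$. The aligned planes with $Z=1$ form a compact connected 5-manifold $\Sigma$, which $S$ identifies with the symmetric matrices in $SU(3)$. Finally, $\rho$ denotes the class with $(Z,S)=(1,0)$. It depends only on $J$ and $\alpha$, and satisfies $\langle\rho,\Gamma\rangle=-\frac14\operatorname{Im}Z(\Gamma)$.

### 2.2 The quartic invariant

Let $I$ be the $SL(V)$-invariant quartic on $\bigwedge^3V$ [Hi], normalized by $I(ae_{123}+bf_{123})=-a^2b^2$. It has rational coefficients. On tensors $t_{ijk}\in\mathbb R^2\otimes\mathbb R^2\otimes\mathbb R^2$ it is $SL_2^3$-invariant, so it equals minus Cayley's hyperdeterminant:

$$-I=\sum_aP_a^2-2\sum_{a<b}P_aP_b+4\,(t_{000}t_{011}t_{101}t_{110}+t_{111}t_{100}t_{010}t_{001}).\tag{2.3}$$

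Here $P_0=t_{000}t_{111}$, $P_1=t_{100}t_{011}$, $P_2=t_{010}t_{101}$ and $P_3=t_{001}t_{110}$.

In the basis $\partial_{z_j},\partial_{\bar z_j}$ the components are $Z$, the $s_j$ and their conjugates. This change of basis multiplies the hyperdeterminant by $(-2i)^6=-64$. By $U(3)$ invariance we get, for all $\Gamma\in W$,

$$64\,I=|Z|^4-2|Z|^2\operatorname{tr}S\bar S+2\operatorname{tr}(S\bar SS\bar S)-(\operatorname{tr}S\bar S)^2+8\operatorname{Re}(Z\det S).\tag{2.4}$$

Next consider three planes $\xi_1,\xi_2,\xi_3$, and put

$$\kappa_1=\langle\xi_2,\xi_3\rangle,\qquad\kappa_2=\langle\xi_3,\xi_1\rangle,\qquad\kappa_3=\langle\xi_1,\xi_2\rangle.$$

If they are pairwise transverse, there is a Darboux basis in which

$$\xi_1=a\,e_{123},\qquad\xi_2=b\,f_{123},\qquad\xi_3=c\,\textstyle\bigwedge_j(e_j+q_jf_j).\tag{2.5}$$

With $q=q_1q_2q_3$ we have $(\kappa_1,\kappa_2,\kappa_3)=(-bc,-acq,ab)$, and (2.3) gives $-I=(ab+acq+bc)^2-4abc^2q$. By continuity, any three planes satisfy

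$$I(\xi_1+\xi_2+\xi_3)=2(\kappa_1\kappa_2+\kappa_2\kappa_3+\kappa_3\kappa_1)-\kappa_1^2-\kappa_2^2-\kappa_3^2.\tag{2.6}$$

In particular $I(\xi_1+\xi_2)=-\langle\xi_1,\xi_2\rangle^2$.

Addition of two planes is a local diffeomorphism to $W$ near any transverse pair. Indeed, counting the $f$'s grades $W$ into pieces of dimensions $1,6,6,1$. The manifold of planes is tangent to the first two at $e_{123}$, and to the last two at $f_{123}$. So sums of two planes fill an open set, and (2.6) gives the polynomial identity

$$I(\Gamma+c\,\xi)=I(\Gamma)+c\,dI_\Gamma(\xi)-c^2\langle\Gamma,\xi\rangle^2\tag{2.7}$$

for every $\Gamma\in W$ and every plane $\xi$.

Define $\Gamma^\#\in W$ by $\langle\Gamma^\#,\cdot\rangle=dI_\Gamma$. If $\Gamma=\xi_1+\xi_2$ with $\kappa=\langle\xi_1,\xi_2\rangle>0$, the terms of (2.6) linear in $\xi_3$ give $\Gamma^\#=2\kappa(\xi_2-\xi_1)$. Hence

$$\xi_1=\frac\Gamma2-\frac{\Gamma^\#}{4\kappa},\qquad\xi_2=\frac\Gamma2+\frac{\Gamma^\#}{4\kappa},\qquad\kappa=\sqrt{-I(\Gamma)}.\tag{2.8}$$

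Such a splitting is thus unique and continuous in $\Gamma$. It is rational when $\Gamma$ and $\kappa$ are.

### 2.3 The special Lagrangian cone

The class of an SLG of phase zero lies in the convex cone $C_0\subset W_0$ generated by $\Sigma$. On $W_0$ we regard $\delta$ as the cubic polynomial

$$\delta=Z^3-Z\operatorname{tr}S\bar S+2\operatorname{Re}\det S=16\,dI_\Gamma(\rho).\tag{2.9}$$

This agrees with (1.1) for $Z>0$, and the second equality follows from (2.4).

**Lemma 1.** *We have $C_0=\{\Gamma\in W_0:\|S\|\le Z,\ \delta\ge0\}$. The interior of $C_0$ is the part where $\delta>0$, and there $\|S\|<Z$. A nonzero boundary point is a sum of at most two aligned planes. It has $I\le0$, with $I<0$ exactly when $\|S\|<Z$.*

*Proof.* To any $\Gamma\in W_0$ associate the Hermitian matrix

$$M(\Gamma)=\begin{pmatrix}Z&s_3&\bar s_2\\ \bar s_3&Z&s_1\\ s_2&\bar s_1&Z\end{pmatrix},$$

which is linear in $\Gamma$. If $S$ is diagonal then $\det M=\delta$, and the two inequalities say exactly that $M\ge0$.

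Let $\xi\in\Sigma$, not necessarily diagonal. Its matrix $S$ is symmetric and special unitary, so $\bar S$ is its adjugate. In particular $S_{23}^2=s_2s_3-\bar s_1$. Using this, and the fact that the rows of $S$ are unit vectors, we find

$$\begin{aligned}\det M(\xi)&=(1-|s_2|^2)(1-|s_3|^2)-|S_{23}|^4\\&=|S_{12}S_{13}|^2+|S_{12}S_{23}|^2+|S_{13}S_{23}|^2\ \ge0.\end{aligned}\tag{2.10}$$

The smaller principal minors are nonnegative too. So $M\ge0$ on $C_0$ in every $SU(3)$ frame. Choosing a frame that diagonalizes a given $\Gamma\in C_0$ proves the inequalities.

Conversely, let $S$ be diagonal and $M\ge0$. If $M$ has rank one, then $|s_j|=Z$ and $s_1s_2s_3=Z^3$, so $\Gamma$ is a diagonal aligned plane.

If $M$ has rank two, we use a standard argument for correlation matrices. The Hermitian matrices with range inside that of $M$ form a 4-dimensional space, and equality of the diagonal entries imposes two conditions. Choose a 2-dimensional space of solutions containing $M$. Its semipositive elements form a pointed sector with $M$ in its interior, and the two edges of this sector have rank one. So $\Gamma$ is a sum of two diagonal aligned planes.

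If $M$ has rank three, subtract a multiple of the plane $\mathbb R^3$ until the rank drops. This proves the description of $C_0$.

If $\delta>0$ then $M>0$, so both inequalities are strict. If $\delta=0$ then $\Gamma-\epsilon\rho\notin C_0$ for all $\epsilon>0$. Finally, a sum of two diagonal aligned planes has $|s_j|=Z$ exactly when the planes share their $j$-th line. This happens for some $j$ exactly when their pairing vanishes. ∎

We write $C(J)\subset W$ for the union of these cones over all phases. The condition $\Gamma\in C(J)$ is closed in $(J,\Gamma)$, and it is open at points where $\delta>0$. On $C(J)\setminus\{0\}$ we have $Z\neq0$.

We will also use that $\delta$ is affine in the direction of any aligned plane:

$$\delta(\Gamma+c\,\xi)=\delta(\Gamma)+c\,d\delta_\Gamma(\xi).\tag{2.11}$$

To see this, take $\xi=(1,\mathbf 1)$ in (2.9), where the $c^2$ and $c^3$ terms cancel. Since $\delta$ is homogeneous of degree three, it follows that for aligned planes

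$$\delta(c_1\xi_1+c_2\xi_2+c_3\xi_3)=c_1c_2c_3\,\delta(\xi_1+\xi_2+\xi_3).\tag{2.12}$$

### 2.4 Three imported results

**(P) Persistence** ([Mc], [J, §2.4]). Let $L$ be a compact connected SLG. If the Calabi-Yau structure is changed sufficiently little, and the Kähler form stays exact on $L$, then $L$ has a $C^1$-small deformation which is an SLG for the new structure. The phase is allowed to change.

**(G) Gluing** ([J, Theorem 9.7]). Let $L_1,\dots,L_n$ be compact connected embedded SLGs of equal phase in a Calabi-Yau threefold. Assume their union is connected, and that its only singularities are transverse double points. Suppose each double point $p$ has a weight $A_p>0$ such that

$$\sum_{p\in L_k}\epsilon_k(p)A_p=0\quad\text{for every }k,$$

where $\epsilon_k(p)=\pm1$ is the sign of the intersection of $L_k$ with the other sheet at $p$. Then $\sum[L_k]$ is the class of a compact connected embedded SLG, obtained by inserting small Lawlor necks.

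Joyce orders the two sheets at $p$ by requiring their characteristic angles to add up to $\pi$. In dimension three the sum is $\pi$ for one ordering and $2\pi$ for the other, and the intersection sign tells which is which. This gives the form above.

**(A) Real approximation** ([PR, Theorem 7.7]). If $H$ is a connected linear algebraic group over $\mathbb Q$, then $H(\mathbb Q)$ is dense in $H(\mathbb R)$.

## 3 Attractor flows and (in)stability

### 3.1 Definition

Let $\Gamma\in W$ have $Z\neq0$ at $J_0$. In coordinates $t^a$ on $\mathcal M$, with special Kähler metric $g_{a\bar b}$, its attractor flow $J_\tau$ is given by

$$\frac{dt^a}{d\tau}=-2\mu\,g^{a\bar b}\bar\partial_{\bar b}|Z|,\qquad\frac{d\mu^{-1}}{d\tau}=|Z|,\qquad\mu(0)=1.$$

Let $\rho_\tau$ be the class $\rho$ belonging to $J_\tau$ and to the phase $\alpha$ of $Z(\Gamma)$. It is a fixed multiple of the Poincaré dual of $\operatorname{Im}(e^{-i\alpha}\Omega)$. The integrated flow equation of [D1, §3.1] therefore reads

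$$\mu^{-1}\rho_\tau=\rho_0+\tau\,\Gamma.\tag{3.1}$$

It follows that $I(\rho_0+\tau\Gamma)=\mu^{-4}/64\ge1/64$. A 3-vector with $I>0$ determines a complex structure continuously [Hi], and for $\rho_\tau$ this is $J_\tau$. Hence $J_\tau$ cannot leave $\mathcal M$ at finite $\tau$, and a flow can only stop by hitting a zero of $Z$.

We call a flow *complete* if it never stops. Complete flows are the admissible terminal branches of [D1]. They include the flows that converge to a regular attractor point, and those along which a flat torus collapses at the boundary of $\mathcal M$.

A *flow tree* is a finite rooted tree of attractor flow segments, each of positive duration, starting with a single trunk. At each split the incoming charge is the sum of the outgoing ones, and all have the same phase. The terminal branches are complete flows. The type 2 splits of [D1] occur at the end of a complete flow, so they play no role in the existence of a tree.

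### 3.2 Flowing through the cone

Apply $16\,dI_\Gamma$ to (3.1). By (2.9) and $dI_\Gamma(\Gamma)=4I$, we obtain an exact evolution law:

$$\mu^{-1}\delta_\tau=\delta_0+64\,\tau\,I(\Gamma).\tag{3.2}$$

**Lemma 2.** *Consider the flow of $\Gamma$ starting at $J_0$.*

*(a) It is complete if and only if $\Gamma\in C(J_0)$ and $I\ge0$. In that case $\Gamma\in C(J)$ for every $J\in\mathcal M$.*

*(b) Suppose $I<0$ and $\Gamma$ is interior to $C(J_0)$. Then $\Gamma$ stays interior for $\tau<\tau_s=\delta_0/(64|I|)$, and at $\tau_s$ it is a sum of two transverse planes of equal phase.*

*(c) If $I<0$ and $\Gamma\in C(J_{\tau_1})$ for some $\tau_1>0$, then $\Gamma$ is interior to $C(J_0)$.*

*Proof.* The flow cannot stop while $\Gamma\in C(J_\tau)$, and $\Gamma$ cannot leave $C(J_\tau)$ while $\delta_\tau>0$. Together with (3.2) and Lemma 1, this proves (b). It also proves completeness in (a) when $\delta_0>0$.

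If $\Gamma\in C(J_0)$, $\delta_0=0$ and $I\ge0$, then $\Gamma$ is a sum of at most two aligned planes $\xi_i$ with $\langle\Gamma,\xi_i\rangle=0$. By (3.1), $\langle\rho_\tau,\xi_i\rangle$ stays zero. The central charge of a plane never vanishes, so the $\xi_i$ keep the phase of $\Gamma$. Thus $\Gamma$ stays in the cone, and the flow is again complete.

For the converse, let $\mathcal P$ be the set of positive multiples of the classes $\rho$, for all complex structures and all phases. It is connected, and $I>0$ on it. For any $J$, it meets $C(J)$, and by Lemma 1 it avoids the boundary of $C(J)$. So $\mathcal P\subset C(J)$. For a complete flow, (3.1) gives $\Gamma=\lim_{\tau\to\infty}\rho_\tau/(\mu\tau)\in\overline{\mathcal P}$. This finishes (a).

In (c), equation (3.2) gives $\delta_\tau>0$ for $\tau<\tau_1$. At $\tau_1$ we have $\|S\|<|Z|$ by Lemma 1. So $\Gamma$ is in the cone slightly before $\tau_1$, and it cannot leave as $\tau$ decreases. ∎

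### 3.3 The inequalities are necessary

*(iii) implies (ii).* We work from the terminal branches to the root, showing that each charge lies in the cone at the start of its branch. For terminal branches this is Lemma 2(a). It passes through a split because the cone of a fixed phase is convex. It passes up a branch by Lemma 2(a) if $I\ge0$, and by Lemma 2(c) if $I<0$. In the latter case we also get $\delta>0$.

*(i) implies (ii).* The class of an SLG lies in $C(J)$, so we only have to exclude $\delta=0$ with $I<0$. In that case (3.2) makes $\delta$ negative after an arbitrarily short flow, and no SLG can exist there. This contradicts (P).

## 4 From (ir)rational planes to smooth SLGs

### 4.1 Disassembling

Let $\Gamma=\xi_1+\xi_2+\xi_3$ be any decomposition into planes. We call it a *triangle* if $\kappa_1,\kappa_2,\kappa_3>0$, so that its intersection quiver is an oriented cycle. Put $u=\langle\Gamma,\xi_3\rangle$ and $w=dI_\Gamma(\xi_3)$. From (2.6),

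$$u=\kappa_1-\kappa_2,\qquad w=2\kappa_3(\kappa_1+\kappa_2)-2u^2,\qquad\kappa_3^2=w+u^2-I(\Gamma).\tag{4.1}$$

So for triangles with a given sum, $(u,w)$ determines all three $\kappa_i$.

**Lemma 3.** *Let $\Gamma$ be interior to $C_0$, with $S\neq0$. There is a nonempty open set $O\subset\Sigma$ and a continuous family of aligned triangles $T(\xi)$, $\xi\in O$, with sum $\Gamma$, such that $u\neq0$ and the map $(u,w):O\to\mathbb R^2$ is a submersion.*

*Proof.* Take any $\xi\in\Sigma$. The ray $\Gamma-c\,\xi$, $c>0$, must leave the cone, and by (2.11) it does so at

$$c(\xi)=\delta(\Gamma)/d\delta_\Gamma(\xi).$$

Put $\xi_3=c(\xi)\,\xi$. By Lemma 1, $\Gamma-\xi_3$ is a sum $\xi_1+\xi_2$ of aligned planes. Neither can be absent, by (2.12). We order them so that $\kappa_3\ge0$.

We first find one $\xi$ for which this is a triangle. In a suitable $U(3)$ frame, $S$ is a unit complex multiple of $\operatorname{diag}(r_1,r_2,r_3)$ with $0\le r_1\le r_2\le r_3$. With $t=r_1/(r_2+r_3)$, the symmetric unitary matrix

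$$\begin{pmatrix}1&0&0\\0&-t&i\sqrt{1-t^2}\\0&i\sqrt{1-t^2}&-t\end{pmatrix}$$

is Hermitian-orthogonal to $S$. Transforming back and multiplying by a phase gives a symmetric $A\in SU(3)$ with $\operatorname{tr}\bar SA=0$.

The three planes $(1,e^{2\pi ik/3}A)$ lie in $\Sigma$, and by (2.2) they have zero pairing with $\Gamma$. Their sum is $3\rho$, and $dI_\Gamma(\rho)=\delta/16>0$. So $dI_\Gamma$ is positive on at least one of them, which we take as $\xi$. Then $u=0$ and $w>0$, and (4.1) gives $\kappa_1=\kappa_2$ and $4\kappa_1\kappa_3=w>0$. This is a triangle.

By (2.8), all nearby $\xi$ give triangles too, depending continuously on $\xi$. In appendix A we show that on a smaller open set $u\ne0$ and $(u,w)$ has rank two. ∎

### 4.2 Making the pieces rational

The planes just found are in general irrational, so they do not close up in $X$. If we give up alignment, this can be cured.

**Lemma 4.** *If $\Gamma$ is rational, every triangle with sum $\Gamma$ is a limit of rational triangles with sum $\Gamma$.*

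*Proof.* Choose rational planes $\eta_n\to\xi_3$ and rational numbers $r_n\to\kappa_3-u$. Put $u_n=\langle\Gamma,\eta_n\rangle$, $w_n=dI_\Gamma(\eta_n)$ and

$$c_n=\frac{r_n^2+I(\Gamma)}{w_n-2u_nr_n}\in\mathbb Q.$$

By (4.1), the numerator and denominator both tend to $4\kappa_2\kappa_3>0$, so $c_n\to1$. By (2.7),

$$-I(\Gamma-c_n\eta_n)=(c_nu_n+r_n)^2,$$

which is a rational square. For large $n$ the class $\Gamma-c_n\eta_n$ is close to $\xi_1+\xi_2$, so it is a sum of two planes close to $\xi_1$ and $\xi_2$. These are rational by (2.8). ∎

We can now restore alignment by a symmetry of the charge. Let $H\subset Sp(V,\omega)$ be the stabilizer of $\Gamma$. It is an algebraic group over $\mathbb Q$.

**Lemma 5.** *Let $\Gamma$ be rational and interior to $C_0$, with $S\neq0$. There is a rational triangle $T$ with sum $\Gamma$, and an element $g$ of the identity component of $H(\mathbb R)$, such that $gT$ is aligned.*

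*Proof.* Fix $\xi\in O$, and let $T_n\to T(\xi)$ be rational triangles as in Lemma 4. Since $(u,w)$ is a submersion, for large $n$ there are points $\xi^{(n)}\to\xi$ in $O$ such that $T(\xi^{(n)})$ has the same $(u,w)$ as $T_n$. These two triangles then have the same $\kappa_i$.

Bring $T(\xi)$ to the form (2.5) with $a=1$ and $q_j=\epsilon_jt$, where $\epsilon_j=\pm1$ and $t>0$. Every nearby triangle takes this form too, with the same signs, in a Darboux basis that depends continuously on the triangle. To see this, first adapt the basis to $\xi_1$ and $\xi_2$. Then $\xi_3$ is the graph of a nondegenerate quadratic form close to the original one, which an element of $SL_3$ near the identity makes proportional to the original one.

The remaining parameters $b,c,t$ are determined by the $\kappa_i$. So the symplectic map $g_n$ between the adapted bases sends $T_n$ to $T(\xi^{(n)})$, and $g_n\to1$. Both triangles have sum $\Gamma$, so $g_n\in H(\mathbb R)$. Take $T=T_n$ and $g=g_n$ for large $n$. ∎

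### 4.3 Assembling

**Lemma 6.** *Let $\Gamma=\xi_1+\dots+\xi_k$, $k\ge2$, be a sum of pairwise transverse rational planes of equal phase. Suppose there are numbers $A_{ij}=A_{ji}>0$ with $\sum_{j\neq i}A_{ij}\langle\xi_i,\xi_j\rangle=0$ for all $i$. Then a multiple of $\Gamma$ is the class of a connected embedded SLG.*

*Proof.* Choose $N$ such that $N\xi_i=m_i[L_i]$, with $L_i$ a flat subtorus and $m_i$ a positive integer. Take $m_i$ generic translates of each $L_i$. Parallel tori are then disjoint, and no point lies on three tori. Any translate of $L_i$ meets any translate of $L_j$, $j\neq i$, transversally in a nonempty set.

Give these intersection points the weight $A_{ij}$. The signed sum of the weights on one translate of $L_i$ is proportional to

$$\sum_{j\ne i}A_{ij}\,m_j\langle L_i,L_j\rangle=\frac{N^2}{m_i}\sum_{j\ne i}A_{ij}\langle\xi_i,\xi_j\rangle=0.$$

So (G) applies. ∎

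A triangle satisfies this balancing condition with $A_{ij}=1/|\langle\xi_i,\xi_j\rangle|$.

We can now prove that *(ii) implies (i) when $\delta>0$ and $S\neq0$.* Let $J$ be the given complex structure, and take $T$ and $g$ from Lemma 5. For the complex structure $g^{-1}Jg$, with holomorphic form $g^*\Omega$, the three rational planes of $T$ have equal phase. By Lemma 6, the torus $(X,g^{-1}Jg)$ contains a connected embedded SLG in a class $N\Gamma$. By (P), the same holds for all complex structures in some neighborhood $\mathcal U$ of $g^{-1}Jg$.

We have no control over the size of $\mathcal U$, but we need none. By (A), applied to the identity component of $H$, there is an $h\in H(\mathbb Q)$ so close to $g$ that $h^{-1}Jh\in\mathcal U$. Let $L$ be the SLG there. Choose a positive integer $m$ with $mh^{-1}\Lambda\subset\Lambda$. Then

$$F=mh^{-1}:(X,J)\longrightarrow(X,h^{-1}Jh)$$

is a holomorphic covering of degree $m^6$. It satisfies $F^*\omega=m^2\omega$ and $F^*(h^*\Omega)=m^3\Omega$. Therefore $F^{-1}(L)$ is an embedded SLG in $(X,J)$.

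Its class is found from $F_*[F^{-1}(L)]=m^6N\Gamma$. On $H_3$ we have $F_*=m^3h^{-1}$, and $h$ fixes $\Gamma$, so

$$[F^{-1}(L)]=m^3N\,\Gamma.$$

The deck group of $F$ consists of translations, and permutes the components of $F^{-1}(L)$ transitively. So all components have the same class, and any one of them is the SLG we want.

### 4.4 Two special cases

Two situations allowed by (ii) remain.

*Attractor points.* Suppose $S=0$, so that $\Gamma=Z\rho$. Then $W_0$ is the kernel of $\langle\Gamma,\cdot\rangle$, and is therefore a rational subspace.

Rational aligned planes are now dense among aligned planes. Indeed, write a given element of $\Sigma$ as $e_{123}$ in a unitary Darboux basis, and take a rational Darboux basis $e'_j,f'_j$ close to this one. The pairing of $\Gamma$ with $e'_1\wedge e'_2\wedge(e'_3+tf'_3)$ is a rational affine function of $t$. It is small at $t=0$ and has slope close to $-Z/4$, so it vanishes at a small rational $t$.

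Since $\Gamma$ is interior to $C_0$, it is interior to the cone on finitely many aligned planes. This survives small perturbations, so we may take the planes rational and pairwise transverse. The positive coefficients expressing $\Gamma$ can then be taken rational as well. Absorbing them, we have $\Gamma=\sum\xi_i$ with

$$\sum_j\langle\xi_i,\xi_j\rangle=\langle\xi_i,\Gamma\rangle=0.$$

So Lemma 6 applies with $A_{ij}=1$.

*Boundary points with $I=0$.* If $\Gamma$ is a plane, a flat subtorus will do. Otherwise, by the proof of Lemma 1, it is a sum of two diagonal aligned planes sharing exactly one line $\mathbb Rv$. (Two such planes sharing two lines also share the third.) This line is the kernel of $x\mapsto x\wedge\Gamma$, so we can take $v$ rational.

The $\omega$-orthogonal complement $v^\omega$ then defines a 5-torus $X'\subset X$, which is a circle bundle over the 4-torus $Y=X'/\mathbb Rv$. The forms $\omega$ and $\iota_v\Omega/|v|$ make $Y$ a flat Calabi-Yau surface. We have $\Gamma=v\wedge\beta$, where $\beta\in H_2(Y,\mathbb Q)$ is a positive combination of two transverse special Lagrangian 2-planes.

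After hyperkähler rotation these 2-planes are complex lines. So $\beta$ is Poincaré dual to a rational positive definite $(1,1)$-form. By the theorems of Lefschetz and Bertini, a multiple of $\beta$ is the class of a smooth connected curve. This curve is an SLG for the original structure on $Y$, and its preimage in $X'$ is a connected embedded SLG in a multiple of $\Gamma$.

This completes the proof that (ii) implies (i).

### 4.5 Back to flow trees

It remains to show that (ii) implies (iii). If $I\ge0$, the single flow is complete by Lemma 2(a). If $I<0$, Lemma 2(b) gives a split into two planes, but these may be irrational. We therefore split a little earlier.

Fix $0<\tau_1<\tau_s$. At $J_{\tau_1}$ the class $\Gamma$ is interior to the cone, and $S\neq0$ since $I<0$. Lemma 3 gives an aligned triangle $(\xi_1,\xi_2,\xi_3)$ with $u\neq0$. For $t$ slightly less than 1, the class $\Gamma-t\xi_3$ is interior to the cone by (2.12). It is also close to $\xi_1+\xi_2$, so it is a sum of two planes which together with $t\xi_3$ form a triangle. Use Lemma 4 to approximate this triangle by a rational one, $(\eta_1,\eta_2,\eta_3)$.

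The affine function $\tau\mapsto\langle\rho_0+\tau\Gamma,\eta_3\rangle$ nearly vanishes at $\tau_1$, and has slope close to $tu\neq0$. So it has a zero $\tau_2$ close to $\tau_1$. By (3.1) and continuity, at $\tau_2$ both $\eta_3$ and $\eta_1+\eta_2$ have the phase of $\Gamma$, and $\eta_1+\eta_2$ is interior to the cone.

Let the flow split there. By Lemma 2(b) and the uniqueness in (2.8), the branch $\eta_1+\eta_2$ later splits into $\eta_1$ and $\eta_2$. The flows of the three planes are complete by Lemma 2(a). This is a rational flow tree with three terminal branches, and the theorem is proved. ∎

At a regular attractor point we have $S=0$ and $Z\neq0$, hence $I>0$. By Lemma 2(a), condition (ii) then holds for every $J$. This gives the consequence announced in the introduction.

## 5 Some (less) familiar examples

The first two subsections concern the diagonal torus $E_\zeta^3$ of [D1, §6], where $E_\zeta=\mathbb C/(\mathbb Z+\zeta\mathbb Z)$. Let $e_j$ and $f_j$ be the cycles $1$ and $\zeta$ of the $j$-th factor.

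We will need the periods of $a\,\mathbb R^3+b\,e^{i\phi}\mathbb R^3$, with $a,b$ real and $0<\phi<\pi$. They are $Z=a+be^{3i\phi}$ and $S=(a+be^{-i\phi})\mathbf 1$, and they give

$$|Z|^2-\|S\|^2=-8ab\sin^2\!\phi\,\cos\phi,\qquad|Z|\,\delta=16a^2b^2\sin^3\!\phi\,\sin3\phi.\tag{5.1}$$

So (ii) holds exactly for $\phi<\pi/3$ if $ab<0$, and exactly for $\phi>2\pi/3$ if $ab>0$.

### 5.1 The mirrors of D0-D6 and D0-D4

The D0-D6 class is $\Gamma=e_{123}-f_{123}$. It has $ab<0$ and $\phi=\arg\zeta$. Hence a multiple of $\Gamma$ contains a connected embedded SLG if and only if $0<\arg\zeta<\pi/3$. This is the whole domain predicted in [D1], whereas gluing the two tori directly only reaches a neighborhood of the wall.

The D0-D4 class is

$$\Gamma=e_{123}-(e_1f_2f_3+f_1e_2f_3+f_1f_2e_3),$$

with wedge products understood. It has $I=4$, and $S=0$ at $\zeta=i$. So a multiple of it contains a connected embedded SLG for every $\zeta$, again as predicted. The same is true throughout the six-dimensional space $\mathcal M$.

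### 5.2 An irrational wall

Now take

$$\Gamma=e_{123}+f_{123}+e_1f_2f_3+f_1e_2f_3+f_1f_2e_3,$$

which has $I=-5$. Its splitting (2.8) is

$$\Gamma=\sum_\pm\frac{5\mp\sqrt5}{10}\;\textstyle\bigwedge_j(e_j+\lambda_\pm f_j),\qquad\displaystyle\lambda_\pm=\frac{1\pm\sqrt5}{2}.$$

By (5.1), a multiple of $\Gamma$ contains a connected embedded SLG exactly when

$$\arg\frac{1+\lambda_+\zeta}{1+\lambda_-\zeta}>\frac{2\pi}3.$$

The boundary of this region is a circular arc, on which the would-be decay products are irrational planes.

In appendix B we show that, for any fixed $N$, each point of this arc has a neighborhood in which $N\Gamma$ contains no SLG, not even a singular one. So *the smallest admissible multiple tends to infinity at the wall*. In particular the multiple in (i) can neither be omitted nor bounded in terms of $\Gamma$ alone.

### 5.3 A simply connected threefold

Let $X=E_1\times E_2\times E_3$, with a rational product Kähler form, and let $G=\mathbb Z_2^2$ act by changing the signs of two coordinates. A projective crepant resolution $\pi:Y\to X/G$ is a simply connected Calabi-Yau threefold with $(h^{1,1},h^{2,1})=(51,3)$ [B]. We have $H_3(Y,\mathbb Q)=H_3(X,\mathbb Q)^G$, compatibly with periods. So a flow tree for $Y$ is also a flow tree for $X$.

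Let $D$ be an exceptional divisor with $-D$ relatively ample, and let $\omega_t$ be the Ricci-flat Kähler form in the class $\pi^*[\omega]-t[D]$. As $t\to0$, these forms converge smoothly to the flat one on compact sets away from the exceptional locus [To, RZ].

Suppose $\Gamma\in H_3(Y,\mathbb Q)$ is the charge of a flow tree. The theorem gives an SLG $L\subset X$ in a multiple of $\Gamma$. The fixed loci of $G$ have real dimension two, so a generic translate of $L$ misses them. It then immerses into $Y$ away from the exceptional locus, and $\omega_t$ is exact on it. Statement (P) is proved by the implicit function theorem in the normal bundle. It therefore applies to immersions, and only needs the structures to be close near $L$.

We conclude that *every rational charge of a flow tree on $Y$ has a multiple represented by a compact connected immersed SLG in $(Y,\omega_t)$, for all sufficiently small $t$.* How small $t$ must be depends on $\Gamma$ and on the complex structure.

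## 6 Conclusions

We have determined which rays in the homology of a polarized abelian threefold contain a smooth connected embedded SLG. They are exactly the ones predicted by attractor flow trees. The answer is an explicit pair of inequalities. It is independent of the moduli when $I\ge0$, and has a single wall, possibly irrational, when $I<0$.

Several questions are left open. Our proof gives no upper bound on the multiple, and section 5.2 shows that any such bound must depend on the moduli. The theorem concerns homology classes. It does not say that a given SLG can be deformed along a whole tree, as envisaged in [D1], nor does it address Hamiltonian isotopy classes as in [TY]. Finally, the passage from local to global existence relies on isogenies. For Calabi-Yau threefolds unrelated to tori, the correspondence remains a conjecture.

## A The map $(u,w)$ has rank two

We finish the proof of Lemma 3. Let $O\subset\Sigma$ be an open set on which $T(\xi)$ is a triangle. On $W_0$ consider the linear functionals

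$$\ell_0=d\delta_\Gamma,\qquad\ell_1=\langle\Gamma,\cdot\rangle,\qquad\ell_2=dI_\Gamma.$$

On $\Sigma$ we have $\ell_0>0$ and $(u,w)=\delta(\Gamma)\,(\ell_1/\ell_0,\ \ell_2/\ell_0)$. Since $S\neq0$, equation (2.2) shows that $\ell_1$ is a nonzero analytic function on $\Sigma$. So we can shrink $O$ until $u\neq0$ on it.

*The three functionals are linearly independent.* Evaluate them on the planes of a triangle $T(\xi)$ with $\xi\in O$. By (2.12) and (4.1), with indices mod 3,

$$\ell_0(\xi_i)=\delta,\qquad\ell_1(\xi_i)=\kappa_{i+1}-\kappa_{i+2},\qquad\ell_2(\xi_i)=2I-2\kappa_i(\kappa_{i+1}+\kappa_{i+2}-\kappa_i).$$

The determinant of this $3\times3$ matrix is

$$4\delta\sum_i\kappa_i(\kappa_i-\kappa_{i+1})(\kappa_i-\kappa_{i+2}).$$

The $\kappa_i$ are positive, and they are not all equal because $u\neq0$. So the determinant is positive by Schur's inequality.

*The rank is two somewhere.* Suppose the rank is at most one throughout $O$, and restrict to an open set where it is constant. By the constant rank theorem, a local level set $K$ has dimension at least four, and some nontrivial combination $au+bw$ is critical at every point of $K$. Let $r$ be its value on $K$. Then

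$$\ell=\delta(\Gamma)(a\ell_1+b\ell_2)-r\ell_0$$

is a nonzero functional on $W_0$, and its restriction to $\Sigma$ vanishes together with its differential along $K$.

Use $SU(3)$ to move a point of $K$ to $S=\mathbf 1$. Nearby points of $\Sigma$ are $S=e^{iA}$, with $A$ real, symmetric and traceless. In these coordinates

$$\ell=\ell_*+\operatorname{tr}(B_1\cos A)+\operatorname{tr}(B_2\sin A),$$

with $\ell_*$ a constant and $B_1,B_2$ real symmetric. Since $A=0$ is critical, $B_2=\beta\mathbf 1$. The Hessian at $0$ is then $-\operatorname{tr}(B_1A^2)$. Its kernel contains the tangent space of $K$, so its rank is at most one.

If $B_1\neq0$, it has two eigenvalues with $b_i+b_j\neq0$, $i\neq j$. The Hessian is then definite on the 2-dimensional space of traceless $A$ supported in the corresponding $2\times2$ block. This is a contradiction.

So $B_1=0$. Then $\ell_*=0$, and $\ell=\beta\operatorname{tr}\sin A$ with $\beta\neq0$. This function is critical only where $\cos A$ is scalar. For small $A$ that means $A^2$ is scalar, which for a traceless symmetric $3\times3$ matrix forces $A=0$. This contradicts $\dim K\ge4$.

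Hence $(u,w)$ is a submersion on a nonempty open subset of $O$.

## B No SLGs on an irrational wall

Let $\Gamma$ be integral, with $-I(\Gamma)$ positive and not a rational square. Suppose that at $J_s$ it is a sum $\xi_1+\xi_2$ of aligned planes, with underlying subspaces $\Pi_1$ and $\Pi_2$. We show that for any fixed $N$, the class $N\Gamma$ contains no special Lagrangian integral current when $J$ is close enough to $J_s$.

Otherwise there are such currents for a sequence $J_n\to J_s$. Their masses $N|Z|$ converge. By the compactness theorem [FF] and lower semicontinuity of mass, a subsequence converges to a special Lagrangian integral cycle $R$ at $J_s$, in the class $N\Gamma$.

*The tangent planes of $R$ are $\Pi_1$ or $\Pi_2$ almost everywhere.* Choose a frame in which $S(\Gamma)$ is diagonal. By the proof of Lemma 1 and by (2.8), $\xi_1$ and $\xi_2$ are then diagonal, and $M(\Gamma)$ has rank two. Let $\nu$ span its kernel. No entry of $\nu$ is zero, because $\|S\|<Z$. The functional $\xi\mapsto\nu^\dagger M(\xi)\nu$ is nonnegative on $\Sigma$ and vanishes on $\Gamma$. So almost every tangent plane $\xi$ of $R$ satisfies $M(\xi)\nu=0$.

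By (2.10), $S(\xi)$ then has at most one nonzero entry above the diagonal. If, say, $S_{23}\neq0$, then $|s_1|=1$ and $|s_2|<1$. In that case $M(\xi)$ has rank two and a kernel vector with first entry zero, which is impossible. So $\xi$ is diagonal, and $M(\xi)=xx^\dagger$ with $|x_j|=1$ and $\sum\bar x_j\nu_j=0$. The last equation describes a triangle in $\mathbb C$ with prescribed side lengths. It has at most two solutions up to a common phase, and these correspond to $\Pi_1$ and $\Pi_2$.

*The subspace $\Pi_1$ is irrational.* If it had a rational generator $\eta$, then $\langle\Gamma,\eta\rangle=\langle\xi_2,\eta\rangle$ would be rational and nonzero. Also $dI_\Gamma(\eta)=2\kappa\langle\xi_2,\eta\rangle$ would be rational, where $\kappa=\langle\xi_1,\xi_2\rangle$. This would make $-I=\kappa^2$ a rational square.

Now write $R=\xi_1m_1+\xi_2m_2$, with positive measures $m_i$. Both are nonzero, since $R$ has class $N\Gamma$. Because $\bigwedge^2\Pi_1\cap\bigwedge^2\Pi_2=0$, the equation $\partial R=0$ holds for each term separately. It says that $m_1$ is invariant under translations along $\Pi_1$. So $m_1$ is invariant under the closure of $\Pi_1$ in $X$, which is a torus of dimension at least four. A nonzero measure with this invariance cannot be carried by a 3-rectifiable set. This contradiction proves the claim.
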